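\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\begin{abstract}
A manifold $X\subset\p^{n+c}$, with $n$ large with respect to $c$, is a complete intersection if it is defined by equations of degree at most $\eps n^2/\log n$, where $\eps>0$ depends only on $c$. It is enough that the canonical class of $X$ be at most this multiple of the hyperplane class. The earlier bounds were linear in $n$. With no restriction on the degrees, $X$ is a complete intersection unless its normal bundle has two large Chern roots which are close in an explicit sense.
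\end{abstract}

\title[Multisecant lines and the Hartshorne Conjecture]{Cones of multisecant lines and the Hartshorne Conjecture for equations of degree up to $n^2/\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper continues the study, undertaken by Ionescu and Russo in \cite{IR}, of the Hartshorne Conjecture for manifolds whose equations have controlled degree. Our main result is that, in each fixed codimension and in large dimension $n$, the conjecture holds for equations of degree up to a constant times $n^2/\log n$.

Let $X\subset\p^{N}$ be a complex projective manifold of dimension $n$ and codimension $c$, with hyperplane class $H$. Hartshorne \cite{Ha} conjectured that $X$ is a complete intersection when $n\geq 2c+1$. This is unknown even for $c=2$ and $n$ arbitrarily large. Ionescu and Russo proved it for manifolds defined by quadrics, and proposed the Fano case as a next step. Barth--Van de Ven and Hartshorne showed that $X$ is a complete intersection when $\deg X$ is small compared with $n$, see \cite{Barth, Ha} and also \cite{ESS, Park}; Fedorov \cite{Fe} has recently settled the range $\deg X\leq n-1$. Faltings' criterion \cite{Fa3} bounds instead the number of equations. Closest to our work is the theorem of Bertram--Ein--Lazarsfeld \cite[Corollary~3]{BEL}, refined in \cite{Park}: a manifold defined by equations of degree at most $N/2c$ is a complete intersection. In codimension two, Ran \cite{Ran}, Ballico--Chiantini \cite{BC} and Holme--Schneider \cite{HS} obtained bounds on the degree of an equation or on the canonical class which are again linear in $n$.

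There is a geometric reason for these linear bounds. The manifolds in \cite{BEL}, \cite{IR} and \cite{Fe} are Fano. Once the degrees exceed $N+1$, the complete intersections to be recognized are of general type, and they are not covered by lines.

Theorem~\ref{main} says that, for $n\geq n_0(c)$, the manifold $X$ is a complete intersection as soon as
\[
K_X=kH\quad\text{with}\quad k\leq \eps(c)\,\frac{n^2}{\log n}.
\]
The same bound on the degrees of the equations of $X$ is therefore sufficient. This range contains all Fano manifolds, but reaches far into general type: the complete intersections in it have degrees up to the order of $(n^2/\log n)^c$. We deduce the result from Theorem~\ref{roots}, which has no hypothesis on the degree. If $X$ is not a complete intersection, its normal bundle has two Chern roots $\alpha,\alpha'$ with $|\alpha|\geq \eps(c)n^2/\log n$ and $\alpha'/\alpha=1+O(\log|\alpha|/n)$.

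The proof finds the missing lines on a larger manifold. We first filter the normal bundle so that the Chern roots of each graded piece form a tight cluster (Section~3). We then extend a piece from $X$ to a Fano complete intersection $Y\supset X$, cut out by those equations already found whose degree is small. The obstructions are killed by a vanishing theorem (Section~2), which we derive from G.~Chen's solution of the $J$-equation \cite{Chen}. Finally we show that the extended bundle splits (Section~4). Otherwise it has a subsheaf of too large a degree, and the lines of $Y$ through a point which meet its degeneracy locus many times sweep out a cone on which that degree grows by a constant times $n$. Positivity of the normal bundle allows a growth of order at most $(k+N+1)/n$. Comparing these two numbers gives the exponent two.

Several ingredients have a history. Lines through a point were used to split bundles in \cite{BV}, and multisecant lines are the main tool of \cite{Ran}. Positivity of characteristic classes was combined with the Schwarzenberger conditions in \cite{HS}. Our algebraization argument adapts those of Grothendieck \cite{SGA2} and Faltings \cite{Fa1}. Constructing the equations in the increasing order of the Chern roots is also the scheme of \cite{Fe}.

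\section{Preliminaries}

\begin{enumerate}
\item[$(*)$] {\it Setting and Chern roots}
\end{enumerate}

We let $X\subset\p^N$ be an irreducible complex projective manifold, possibly degenerate, of dimension $n$ and codimension $c$. Its normal bundle is $\N$; recall that $\N(-1)$ is globally generated. {\it The number $c$ is fixed, and $n$ is always assumed larger than a bound depending only on $c$.} The letter $C$ denotes a positive constant depending only on $c$, not always the same one. Constants with a subscript also depend only on $c$, and are fixed once chosen. Projective bundles parametrize quotients.

By the Barth--Larsen Theorem \cite{Lar}, $\pi_k(\p^N,X)=0$ for $k\leq n-c+1$. Thus $X$ is simply connected, $\Pic(X)=\Z H$ and $H^{2k}(X,\Z)=\Z H^k$ for $2k\leq n-c$. We regard first Chern classes as integers, and write $\mu=c_1/\operatorname{rk}$ for the slope. Vector bundles have rank at most $c$, except for those obtained from them by tensor operations. For a bundle $F$ of rank $r$ we may write
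\[
c(F)=\prod_{i=1}^r(1+\alpha_iH)
\]
with algebraic integers $\alpha_i$, the {\it roots} of $F$. We number them so that their real parts satisfy $a_1\geq\dots\geq a_r$. The roots of $\bigwedge^jF$ are the sums $\alpha_I=\sum_{i\in I}\alpha_i$ with $|I|=j$. The same notions apply on any manifold $Y$ with $X\subseteq Y\subseteq\p^N$, and restriction to $X$ preserves the roots. If a line bundle $\xi$ is a quotient of a pull-back of $F$, then
\begin{equation}\label{relation}
\prod_i(\xi-\alpha_iH)=0
\end{equation}
in complex cohomology, and similarly for $\bigwedge^jF$.

Let $\mu_1\geq\dots\geq\mu_r$ be the Harder--Narasimhan slopes of $F$, repeated according to the ranks. Each Harder--Narasimhan factor $G$ satisfies Bogomolov's inequality $2\operatorname{ch}_2(G)\leq\operatorname{rk}(G)\mu(G)^2H^2$. Adding these inequalities gives
\begin{equation}\label{bog}
\sum_i\alpha_i^2\leq\sum_i\mu_i^2.
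\end{equation}

\begin{Definition}
A bundle $F$ on $X$ has {\it size} $D$, a positive integer, if $F(D)$ and $F^*(D)$ are nef. It has {\it width} $w$ if it has some size $D\leq nw$ and $|\alpha_i-\mu(F)|\leq w$ for all $i$.
\end{Definition}

Both numbers are meant as upper bounds. If $F$ is nef, so is $F^*\otimes\det F=\bigwedge^{r-1}F$. Hence an ample bundle $F$ has size $c_1(F)$.

\begin{Lemma}\label{size}
Let $F$ have size $D$. Then:
\begin{enumerate}
\item its roots satisfy $|\alpha_i|\leq CD$ and $|\operatorname{Im}\alpha_i|\leq CD/n$;
\item its subbundles and quotient bundles have size $CD$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $c_k(F(D))=\gamma_kH^k$. As $F(D)$ is nef, all Schur polynomials of degree at most $n$ in the $\gamma_k$ are nonnegative, see \cite[Chapter~8]{Laz}. In particular $0\leq\gamma_k\leq\gamma_1^k\leq(2cD)^k$, which bounds the roots. Put $m=\lfloor n/r\rfloor$. The nonzero minors of order at most $m$ of the Toeplitz matrix $(\gamma_{j-i})$ are skew Schur polynomials of degree at most $n$, hence are nonnegative. By a theorem of Schoenberg \cite{Sch}, a polynomial $\sum_{k\leq r}\gamma_kz^k$ with this property and with $\gamma_0=1$ has no zero in the sector $|\arg z|<\pi m/(m+r-1)$. So the nonzero roots of $F(D)$ have argument at most $C/n$ in absolute value. This gives (1).

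If $Q$ is a quotient bundle, $Q(D)$ is nef. Its roots are among those of $F(D)$, so $c_1(Q(D))\leq CD$, and the remark preceding the lemma applies. Subbundles are treated by duality.
\end{proof}

\begin{enumerate}
\item[$(**)$] {\it Intersection numbers of two nef classes}
\end{enumerate}

The large dimension enters through the following inequality. For an integer $M\geq1$ put $\kappa_M=2M\log(2M)$.

\begin{Lemma}\label{key}
Let $\xi,H$ be nef line bundles on an irreducible projective variety of dimension $m$. Assume that $\prod_{i=1}^M(\xi-\beta_iH)=0$ in cohomology, where $|\beta_i|\geq b>0$. Then the numbers $u_k=\xi^kH^{m-k}$ satisfy
\[
(m-k)\,u_{k+1}\geq(m-k-\kappa_M)\,b\,u_k\qquad(0\leq k<m).
\]
\end{Lemma}

\begin{proof}
We may assume that $u_k>0$ and $m-k>\kappa_M$. Put $\rho=u_{k+1}/u_k$. The Khovanskii--Teissier inequalities \cite[Section~1.6]{Laz} give $0\leq u_{k+i}\leq\rho^iu_k$. Let $K=\lfloor(m-k)/M\rfloor$, so that $K\geq(m-k)/2M$. The linear form $x^i\mapsto u_i$, on polynomials of degree at most $m$, kills the multiples of $\prod(x-\beta_i)$. One such multiple is $x^k\prod(1-x^K/\beta_i^K)$. Expanding it, we find
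\[
u_k\leq\big((1+(\rho/b)^K)^M-1\big)u_k .
\]
Hence $(\rho/b)^K\geq2^{1/M}-1\geq1/2M$, and $\rho/b\geq1-\log(2M)/K$.
\end{proof}

\begin{Proposition}\label{slope}
Let $Y$ be a manifold with $X\subseteq Y\subseteq\p^N$, and let $E$ be a bundle on $Y$ such that $E|_X$ has size $D$. Let $W$ be a projective manifold of dimension at least $n/2$, with a morphism to $Y$ which is generically finite onto its image. If the pull-back of $(\bigwedge^jE)(-g)$ to $W$ has a nonzero section, then
\[
g\leq a_1+\dots+a_j+CD/n.
\]
\end{Proposition}

\begin{proof}
Choose an integer $T$ with $jD\leq T\leq CD$ such that $b:=T-(a_1+\dots+a_j)\geq D$. The bundle $E'=(\bigwedge^jE)^*(T)$ is nef on $X$, and its roots have real part at least $b$. Let $\widetilde W$ be the blow-up of $W$ along the zero scheme of the section, with exceptional divisor $\mathcal E$. On $\widetilde W$, the bundle $E'$ has the quotient $\xi=(T-g)H-\mathcal E$.

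Let $V$ be the refined intersection product of $X$ and $\widetilde W$ over $\p^N$. Since $\N$ is globally generated, $V$ is represented by an effective cycle on the preimage of $X$, see \cite[Theorem~12.1]{Fu}. It has dimension $m=\dim W-c$, and its class on $\widetilde W$ is $(\deg X)H^c$. Thus
\[
H^m\cdot V>0,\qquad \xi H^{m-1}\cdot V\leq(T-g)H^m\cdot V.
\]
On each component of $V$, the class $\xi$ is nef and satisfies the relation \eqref{relation} for $E'$. Apply Lemma~\ref{key} with $k=0$ and add over the components. We get $T-g\geq b(1-C/n)$, which is the claim.
\end{proof}

\section{A vanishing theorem}

Lemma~\ref{key} suggests that $\xi-\theta H$ retains some positivity until $\theta$ is very close to $b$, although it need not be nef. To turn this into a vanishing theorem we use the numerical criterion for the $J$-equation, due to G.~Chen; see also Datar--Pingali \cite{DP}.

\begin{Theorem}[\cite{Chen}]\label{chen}
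Let $Z$ be a projective manifold of dimension $v$, with a K\"ahler class $A$ and a K\"ahler form $\chi$. Assume that
\[
m\,[\chi]A^{m-1}\cdot V\leq\tau A^m\cdot V
\]
for every irreducible subvariety $V\subseteq Z$ of dimension $m$, where $1\leq m\leq v$. Then for every $\tau'>\tau$ there is a K\"ahler form $\omega\in A$ with $\tr_\omega\chi<\tau'$ everywhere.
\end{Theorem}

More precisely, \cite{Chen} solves the equation $\tr_\omega\chi+f\chi^v/\omega^v=\tau'$ under the hypothesis that $m[\chi]A^{m-1}\cdot V\leq(\tau'-(v-m)\epsilon)A^m\cdot V$ for some $\epsilon>0$ and all $V$. We take for $f$ the constant determined by integrating the equation, which is positive.

\begin{Theorem}\label{vanishing}
Let $Z$ be a projective manifold of dimension $v$, with an ample line bundle $\xi$ and a globally generated line bundle $H$. Assume that $\prod_{i=1}^M(\xi-\beta_iH)=0$ in cohomology, where $|\beta_i|\geq b>0$. If $q<v$ and the integer $\theta$ satisfies
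\[
(1-\theta/b)\,v>2(q+\kappa_M),
\]
then $H^q(Z,\O_Z(\theta H-\xi))=0$.
\end{Theorem}

\begin{proof}
For $\theta\leq0$ this is Kodaira's theorem, so let $0<\theta<b$. Put $A=\xi+bH$. For an irreducible $V\subseteq Z$ of dimension $m$, let $p_k=\binom mk b^{m-k}\xi^kH^{m-k}\cdot V$, and let $p_{m+1}=0$. Then
\[
\sum p_k=A^m\cdot V,\qquad\sum(m-k)p_k=mb\,HA^{m-1}\cdot V.
\]
Lemma~\ref{key} gives $(k+1)p_{k+1}\geq(m-k-\kappa_M)p_k$, an inequality which also holds for $k=m$. Summing over $k$ yields $2\sum(m-k)p_k\leq(m+\kappa_M)\sum p_k$. Therefore
\[
m\,HA^{m-1}\cdot V\leq\frac{v+\kappa_M}{2b}\,A^m\cdot V.
\]
Let $\eta$ be a semipositive form representing $H$. Apply Theorem~\ref{chen} to the sum of $\eta$ and a small multiple of a K\"ahler form in $A$. For any $\epsilon>0$ we obtain a K\"ahler form $\omega\in A$ with $\tr_\omega\eta<(v+\kappa_M)/2b+\epsilon$.

The line bundle $L=\xi-\theta H$ has a metric with curvature form $\omega-(b+\theta)\eta$. With respect to $\omega$, the eigenvalues of this form are at most $1$. Their sum is at least
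\[
\frac{b-\theta}{2b}\,v-\kappa_M-2b\epsilon,
\]
which exceeds $q$ for small $\epsilon$. So any $v-q$ of the eigenvalues have a positive sum. The Bochner--Kodaira--Nakano inequality \cite[Chapter~VII]{Dem} gives $H^{v-q}(Z,K_Z\otimes L)=0$, and we conclude by Serre duality.
\end{proof}

\begin{Proposition}\label{sym}
There is a constant $C_0\geq1$ with the following property. Let $F_1,\dots,F_l$ be bundles on $X$ of widths $w_1,\dots,w_l$, where $l\leq c+2$. If $q\leq2$, $j_k\geq0$ and $t<\sum_kj_k(\mu(F_k)-C_0w_k)$, then
\[
H^q\big(X,S^{j_1}F_1^*\otimes\dots\otimes S^{j_l}F_l^*\otimes\O_X(t)\big)=0.
\]
\end{Proposition}

\begin{proof}
Discard the factors with $j_k=0$; if none is left, use Kodaira's theorem. Let $F_k$ have rank $r_k$ and size $D_k\leq nw_k$. Choose an integer $T_k$ with $D_k<T_k\leq CD_k$ such that the roots of the ample bundle $F_k(T_k)$ have positive real part. Let $Z$ be the fibre product over $X$ of the $\p(F_k(T_k))$, with tautological classes $\xi_k$. Put $f=\dim Z-n\leq C$ and
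\[
\xi=\sum(j_k+r_k)\xi_k,\qquad\theta=t+\sum\big(j_kT_k+r_k(\mu(F_k)+T_k)\big).
\]
Then $\xi$ is ample, and by relative duality the group in question is $H^{q+f}(Z,\O_Z(\theta H-\xi))$.

Each $\xi_k$ satisfies \eqref{relation}. By the Cayley--Hamilton Theorem, $\prod(\xi-\beta H)=0$, where $\beta$ runs over the $M=\prod r_k\leq C$ sums $\sum(j_k+r_k)(\alpha^{(k)}+T_k)$, with $\alpha^{(k)}$ a root of $F_k$. Let $b$ be the least real part of these sums. Then
\[
0<b\leq Cn\sum j_kw_k,
\]
\[
b-\theta\geq\sum j_k\mu(F_k)-t-\sum(j_k+r_k)w_k>(C_0-c-1)\sum j_kw_k.
\]
So $(1-\theta/b)\dim Z>(C_0-c-1)/C$, and Theorem~\ref{vanishing} applies when $C_0$ is large.
\end{proof}

\section{Filtering the normal bundle}

A gap between the roots is reflected by the Harder--Narasimhan filtration. We show that the degeneracy locus of the corresponding subsheaf has degree less than one, and is therefore empty.

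\begin{Proposition}\label{gap}
There is a constant $C_1$ with the following property. Let $F$ be a bundle on $X$ of rank $r$ and size $D$, such that
\[
a_1-a_r\geq C_1D\log(2D)/n.
\]
Then, for some $j$ with $a_j>a_{j+1}$, there is a subbundle of $F$ whose roots are $\alpha_1,\dots,\alpha_j$.
\end{Proposition}

\begin{proof}
Put $\sigma=a_1-a_r$, and choose $j$ with $\gamma:=a_j-a_{j+1}\geq\sigma/c$. Let $\delta=CD/n$ bound both the imaginary parts of the roots and the error term in Proposition~\ref{slope}. By increasing $C_1$ we may make $\gamma/\delta$ as large as we wish. The constants $C$ below do not depend on $C_1$.

We first find a subsheaf. Put $x_i=\sum_{k\leq i}(a_k-\mu_k)$, so that $x_0=x_r=0$. Proposition~\ref{slope}, with $W=Y=X$, gives $x_i\geq-\delta$ when $i$ is the rank of a term of the Harder--Narasimhan filtration. Between two such ranks $x_i$ is concave, so $x_i\geq-\delta$ for all $i$. In particular $\mu_1-\mu_r\leq\sigma+2\delta$. Let $y_i=a_i-a_{i+1}+\mu_i-\mu_{i+1}\geq0$. Summation by parts and \eqref{bog} give
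\[
\sum_{i<r}x_iy_i=\sum a_i^2-\sum\mu_i^2\leq c\delta^2 .
\]
Consequently
\[
(x_j+\delta)\gamma\leq\sum_{i<r}(x_i+\delta)y_i\leq c\delta^2+\delta(2\sigma+2\delta),
\]
whence $|x_j|\leq C\delta\leq\gamma/2$. Moreover,
\[
\mu_j-\mu_{j+1}=\gamma-2x_j+x_{j-1}+x_{j+1}\geq\gamma-C\delta>0.
\]
So the filtration has a term $G$ of rank $j$. Its degree is $g=\beta-x_j$, where $\beta=\alpha_1+\dots+\alpha_j$. The number $\beta$ is real, because $a_j>a_{j+1}$ and the roots are stable under conjugation.

We now prove that $G$ is a subbundle. Let $\Sigma$ be the zero scheme of $\O_X(g)\to\bigwedge^jF$. If it is not empty, its codimension lies between $2$ and $M=\binom rj$. Take $T$, $b=T-\beta$ and the nef class $\xi=\rho H-\mathcal E$ on the blow-up of $X$ along $\Sigma$, as in the proof of Proposition~\ref{slope}. Here $\rho=T-g\leq b+\gamma/2$. Put $u_k=\xi^kH^{n-k}/H^n$. Then $u_0=1$, $u_1=\rho$ and $0\leq u_k\leq\rho^k$. For $k\leq M$ the number $u_k$ is an integer, since the direct image of $\xi^k$ lies in $H^{2k}(X,\Z)=\Z H^k$.

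One root of $(\bigwedge^jF)^*(T)$ is $b$. The others, say $\beta_2,\dots,\beta_M$, have real part at least $b+\gamma$. Put $K=\lfloor n/2M\rfloor$ and $v_k=u_{k+1}-bu_k$, so that $|v_k|\leq(\rho+b)\rho^k$. For $k<M$, the linear form $x^i\mapsto u_i$ kills
\[
x^k(x-b)\prod_{i=2}^M(1-x^K/\beta_i^K).
\]
Expanding, and using $\rho,b,\gamma\leq CD$, we get
\[
|v_k|\leq CD^M\Big(\frac{b+\gamma/2}{b+\gamma}\Big)^K\leq CD^Me^{-\gamma n/(CD)}\leq CD^M(2D)^{-C_1/C}.
\]
If $C_1$ is large, the integer $u_{k+1}-\rho u_k=v_k-v_0u_k$ has absolute value less than $1$. Hence $u_k=\rho^k$ for all $k\leq M$. But if $\Sigma$ were nonempty of codimension $k$, then $(\rho^k-u_k)H^n$ would be the degree of its top-dimensional Segre class, which is positive. So $\Sigma$ is empty and $G$ is a subbundle. Its roots are $j$ of the $\alpha_i$, with sum at least $\beta-\gamma/2$. They must be the first $j$.
\end{proof}

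\begin{Theorem}\label{filtration}
There are constants $\eps_0>0$ and $C_2$ such that, if $\log(2c_1(\N))\leq\eps_0n$, there are subbundles
\[
\N=\N_1\supset\N_2\supset\dots\supset\N_{l+1}=0
\]
with the following properties:
\begin{enumerate}
\item the slopes $s_i$ of $Q_i=\N_i/\N_{i+1}$ satisfy $1\leq s_1<\dots<s_l$;
\item $Q_i$ has width $C_2s_i\log(2s_i)/n$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $F$ be a nonzero quotient bundle of $\N$. It is ample, of slope at least $1$ and of size $D=c_1(F)\leq Cc_1(\N)$. Apply Proposition~\ref{gap} to $F$, then to the subbundle obtained, and so on as long as possible. There are fewer than $c$ steps. By Lemma~\ref{size} we end with a nonzero subbundle $Q\subseteq F$ of size $CD$ and width $CD\log(2D)/n$. Its roots have larger real part than the other roots of $F$. In particular $\mu(Q)\geq\mu(F)\geq\max(1,D/c)$, so $Q$ has width $C\mu(Q)\log(2\mu(Q))/n$. Start with $F=\N$, call $Q_l$ the subbundle found, and repeat with $F/Q$.
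\end{proof}

\section{Extension to manifolds covered by lines}

For a manifold $Y\subseteq\p^N$, let $Y^\circ\subseteq\C^{N+1}\setminus\{0\}$ be its punctured affine cone. When $X\subseteq Y$, put $U=X^\circ\times Y^\circ$, with coordinates $(x,y)$. The diagonal $\Delta\cong X^\circ$ is defined in $U$ by the functions $z_i=y_i-x_i$. The word {\it homogeneous} refers to the diagonal action of $\C^*$.

We shall use the following theorem of Faltings \cite{Fa2}, see also \cite{Ba}. If $J$ is an irreducible projective variety, every formal rational function along the intersection of $J$ with at most $\dim J-1$ hyperplanes is a rational function on $J$.

\begin{Lemma}\label{algebraic}
Let $Y$ be a manifold with $X\subseteq Y\subseteq\p^N$.
\begin{enumerate}
\item If $E$ is a bundle on $Y$, every homogeneous formal section along $\Delta$ of its pull-back to $U$ extends to $U$.
\item Every formal section of $\O_Y(e)$ along $X$ extends to $Y$.
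\end{enumerate}
\end{Lemma}

\begin{proof}
The quotient $U/\C^*$ is a smooth open subset of the join $J\subset\p^{2N+1}$ of $X$ and $Y$. We have $\dim J\geq2n+1\geq N+2$, and $\Delta/\C^*$ is cut out on $J$ by the $N+1$ hyperplanes $z_i=0$. By Faltings' theorem the section in (1) is rational. By faithful flatness of completion it is regular near $\Delta$. Every divisor of $J$ meets $\Delta/\C^*$ for dimension reasons, so the section has no poles on $U$.

For (2), pull the section back to a formal function along $\Delta$ and apply (1). The derivatives in $x$ of the resulting function on $U$ vanish formally along $\Delta$, hence everywhere. So the function depends only on $y$.
\end{proof}

\begin{Proposition}\label{extension}
Let $Y\supseteq X$ be a smooth complete intersection in $\p^N$, and let $Q$ be a bundle on $X$ such that
\[
H^2(X,Q\otimes Q^*\otimes S^jN_{X/Y}^*)=0\quad\text{for all }j\geq1.
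\]
If $\Lambda\subset\p^N$ is a general linear space of codimension $c$, then $Q|_{X\cap\Lambda}$ extends to a vector bundle on $Y\cap\Lambda$.
\end{Proposition}

\begin{proof}
The hypothesis allows us to extend $Q$ successively to all infinitesimal neighbourhoods of $X$ in $Y$. Pulling back, we get a formal vector bundle $\F$ along $\Delta\subset U$. Put $\F_k=\F/(z)^k\F$.

We claim that $\F$ is generated by homogeneous formal sections. Let $f_1,\dots,f_s$ be the equations of $Y$. The sheaf $\mathcal G=\bigoplus_k(z)^k\F/(z)^{k+1}\F$ is the quotient of $Q\otimes\C[z]$ by the forms $\sum_iz_i\partial_if_j(x)$. These are independent at each point of $X^\circ$, so $\mathcal G$ has a Koszul resolution of length $s\leq c$. The spaces $H^i(X^\circ,Q)=\bigoplus_tH^i(X,Q(t))$ are finite dimensional for $0<i<n$. Hence $H^1(\mathcal G)$ is a finitely generated $\C[z]$-module. The same resolution shows that $H^0(\mathcal G_k)$ vanishes in any given degree when $k$ is large, because $H^i(X,Q(t))=0$ for $i<n$ and $t\ll0$. So the formal sections of $\F$ of a given degree form a finite dimensional space.

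The images of the connecting maps $\partial_k:H^0(\F_k)\to H^1(\mathcal G_k)$ form a submodule of $H^1(\mathcal G)$. Choose $k_0$ so that it is generated by its terms with $k\leq k_0$. If $k>k_0$ and $\sigma\in H^0(\F_k)$, we can write
\[
\partial_k\sigma=\sum_{|\nu|=k-k_0}z^\nu\partial_{k_0}\sigma_\nu .
\]
Then $\sigma-\sum z^\nu\sigma_\nu$ lifts to $\F_{k+1}$. The successive corrections converge, and can be chosen homogeneous if $\sigma$ is. Thus each homogeneous section of $\F_{k_0+1}$ agrees on $\Delta$ with a homogeneous formal section. Since $U$ is quasi-affine, such sections generate $\F_{k_0+1}$, and the claim follows. It holds for $\F^*$ as well.

The vector field $\vartheta=\sum y_i\,\partial/\partial y_i$ is tangent to the fibres of $U\to Y$. It therefore acts on the formal sections of $\F$ and $\F^*$ of each degree. Choose finitely many homogeneous generators $\sigma_a$ of $\F$ and $\sigma'_b$ of $\F^*$ which are generalized eigenvectors of $\vartheta$, none of them identically zero on $\Delta$. By Lemma~\ref{algebraic}~(1), their restrictions to $X^\circ\times X^\circ$ extend to global sections, and the pairings $\langle\sigma'_b,\sigma_a\rangle$ extend to functions on $U$. On global sections $\vartheta$ comes from an action of $\C^*$, so it is semisimple with integer eigenvalues. Hence all these sections and functions are bihomogeneous.

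The pairings thus define a map $\Phi:\mathcal A\to\mathcal B$ between direct sums of line bundles on $X\times Y$. Its rank is at most $r=\operatorname{rk}Q$ everywhere, since the larger minors vanish formally along the diagonal. The rank equals $r$ on the diagonal. Over $X\times X$, the map factors through $\mathrm{pr}_2^*Q$. The closed set where the rank is less than $r$ misses the diagonal of $\p^N\times\p^N$, so it has dimension less than $N$. Its fibre over a general $x\in X$ has dimension less than $c$, and is missed by a general $\Lambda$. So $\Phi(x,\cdot)$ has constant rank $r$ on $Y\cap\Lambda$. Its image is a vector bundle, whose restriction to $X\cap\Lambda$ is $Q$ by the factorization.
\end{proof}

The next lemma combines the Schwarzenberger conditions with the argument used by P\'olya for integer-valued entire functions.

\begin{Lemma}\label{integer}
The roots of a bundle $Q$ on $X$ of width $n/20$ are integers.
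\end{Lemma}

\begin{proof}
After a twist we may assume that $|\alpha_i|\leq w:=n/20+1$. Let $m=\lfloor(n-c)/2\rfloor$. By the Barth--Larsen Theorem, a linear embedding $\p^m\subset\p^N$ is homotopic to a map into $X$. Pull $Q$ back by this map. The Chern character of a topological bundle on $\p^m$ is a polynomial with integer coefficients in $e^H-1$. So $\sum_i\binom{\alpha_i}{k}\in\Z$ for $k\leq m$, that is, $\sum_iP(\alpha_i)\in\Z$ for every integer-valued polynomial $P$ of degree at most $m$.

Take $k=\lfloor n/5\rfloor$ and $P(x)=\binom{x+k}{2k+1}$. For $|x|\leq w$ we have
\[
|P(x)|\leq\frac{k!^2}{(2k+1)!}\;w\prod_{j=1}^k\Big(1+\frac{w^2}{j^2}\Big)\leq4^{-k}e^{\pi w}.
\]
This decays exponentially in $n$, as $\pi/20<(\log4)/5$. Hence the integers $\sum_i\alpha_i^jP(\alpha_i)$, for $0\leq j<c$, all vanish. By Vandermonde's determinant, applied to the distinct roots, $P(\alpha_i)=0$ for every $i$.
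\end{proof}

We can now bring in the lines.

\begin{Theorem}\label{split}
There is a constant $\eps_1>0$ with the following property. Let $Y\supseteq X$ be a smooth complete intersection in $\p^N$ whose degrees add up to at most $n/4$. Let $E$ be a bundle on $Y$ such that $E|_X$ has width $\eps_1n$. Then $E$ is a direct sum of line bundles.
\end{Theorem}

\begin{proof}
Take $\eps_1\leq1/20$, so that the roots $\alpha_1\geq\dots\geq\alpha_r$ are integers. We claim that every subsheaf of $E$ of rank $j$, with $0<j<r$, has degree at most $\beta=\alpha_1+\dots+\alpha_j$.

Suppose not. Then $(\bigwedge^jE)(-g)$ has a nonzero section $\sigma$, for some $g>\beta$. Fix $x\in Y$ with $\sigma(x)\neq0$, and let $\mathcal L_x\subseteq\p^{N-1}$ be the variety of lines of $Y$ through $x$. It is defined by at most $n/4$ equations, so $\dim\mathcal L_x\geq3n/4$. For $\ell\in\mathcal L_x$, let $\nu(\ell)$ be the length of the zero scheme of $\sigma|_\ell$. The function $\nu$ is finite and upper semicontinuous.

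Let $B\subseteq\mathcal L_x$ be closed and irreducible, and let $k$ be the generic value of $\nu$ on $B$. Let $W$ be the universal line over a desingularization of $B$. It maps birationally onto a cone with vertex $x$, contracting a section $W_0$. The divisorial part of the zero scheme of $\sigma$ on $W$ has degree $k$ on the fibres and is disjoint from $W_0$. Since $H$ is trivial on $W_0$, this divisor is linearly equivalent to $kH$. Dividing by its equation, we obtain a section
\begin{equation}\label{cone}
0\neq\sigma'\in H^0\big(W,({\textstyle\bigwedge^j}E)(-g-k)\big)
\end{equation}
which has exactly $\nu(\ell)-k$ zeros on a fibre lying over $\ell$.

Put $M=\binom rj$. If $\dim B=M-1$, then $\nu$ cannot be constant on $B$. Indeed, $\sigma'$ would vanish nowhere, whereas the top Chern class $\prod_I(\alpha_I-g-k)H^M$ is nonzero on $W$, because $g+k>\beta\geq\alpha_I$. Cutting with general hyperplanes, we deduce that every $B$ of dimension at least $M-1$ contains a subvariety of codimension at most $M-1$ on which $\nu>k$.

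Start from a component of $\mathcal L_x$ and apply this $\lfloor n/4M\rfloor$ times. We reach a variety $B$ with $\dim B\geq n/2$ and $k\geq\lfloor n/4M\rfloor$. Now $E|_X$ has size at most $\eps_1n^2$. So Proposition~\ref{slope}, applied to \eqref{cone}, gives $g+k\leq\beta+C\eps_1n$. For small $\eps_1$ this is a contradiction, and the claim is proved.

The claim says that the vector $(\mu_i)$ of Harder--Narasimhan slopes of $E$ is majorized by $(\alpha_i)$. By \eqref{bog} and the strict convexity of the sum of squares, $\mu_i=\alpha_i$ for all $i$. Moreover, every Harder--Narasimhan factor $G$ gives equality in Bogomolov's inequality. The same inequality for $G^{**}$ then shows that $G=G^{**}$ outside a set of codimension at least three. The sheaf $G^{**}(-\mu(G))$ is reflexive and semistable, with $c_1=0$ and $\operatorname{ch}_2=0$. By \cite[Theorem~2]{Si} it is an iterated extension of stable bundles with vanishing Chern classes, and these are unitary flat by \cite{UY}. As $Y$ is simply connected, the sheaf is trivial.

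So $E$ is an iterated extension of line bundles on an open set $Y_0$ whose complement has codimension at least three. Since $H^1(Y_0,\O(t))=H^1(Y,\O_Y(t))=0$ for all $t$, it splits on $Y_0$, and hence on $Y$.
\end{proof}

\section{The Hartshorne Conjecture beyond the linear range}

Recall the statement from \cite{Ha}.

\begin{Conjecture}[HC]
A manifold of dimension $n\geq2c+1$ in $\p^{n+c}$ is a complete intersection.
\end{Conjecture}

The following two theorems are our main results.

\begin{Theorem}\label{roots}
For each $c$ there are positive constants $n_0,\eps,C$ with the following property. Let $X\subset\p^{n+c}$ be a manifold of dimension $n\geq n_0$ which is not a complete intersection. Then two of the $c$ roots of its normal bundle, say $\alpha$ and $\alpha'$, satisfy
\[
|\alpha|\geq\eps\,\frac{n^2}{\log n}\qquad\text{and}\qquad|\alpha-\alpha'|\leq C\,\frac{|\alpha|\log|\alpha|}{n}.
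\]
\end{Theorem}

\begin{proof}
We have $c\geq2$. Let $\eps_2\leq\eps_0$ be a small constant. If $\log(2c_1(\N))>\eps_2n$, let $\alpha$ be a root of largest modulus and $\alpha'$ any other root. Then $\log|\alpha|\geq\eps_2n/2$ and $|\alpha-\alpha'|\leq2|\alpha|$, so both inequalities hold.

Assume from now on that $\log(2c_1(\N))\leq\eps_2n$, and take the filtration of Theorem~\ref{filtration}. Put $w_i=2C_2s_i\log(2s_i)/n$. As $s_i\leq Cc_1(\N)$ and $\eps_2$ is small, we have
\begin{equation}\label{tight}
C_0w_i\leq s_i/4\quad\text{for all }i.
\end{equation}
Suppose that some $Q_i$ of rank at least two has $w_i>\eps_2n$. Then $s_i\geq n^2/(C\log n)$, and any two roots of $Q_i$ have the required properties. It therefore suffices to show that $X$ is a complete intersection when
\begin{equation}\label{small}
w_i\leq\eps_2n\quad\text{whenever }\operatorname{rk}Q_i\geq2.
\end{equation}

A manifold is a complete intersection as soon as a general linear section of positive dimension is one. So we are free to cut by general hyperplanes, and we shall use at most $2c^2$ of them. Roots and sizes are preserved. Because of the factor $2$ in its definition, $w_i$ remains a width of $Q_i$.

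We construct inductively complete intersections
\[
\p^N=Y_1\supset Y_2\supset\dots\supset Y_{l+1}\supseteq X,
\]
smooth along $X$, with $N_{X/Y_i}=\N_i$. Note that any set of equations vanishing on $X$, with independent differentials at every point of $X$, defines an integral complete intersection. Indeed, every component of their zero scheme has dimension at least $n$ and so meets $X$, along which that scheme is smooth. Its singular locus misses $X$, and thus has dimension less than $c$.

Suppose that $Y_i$ has been constructed. We first show that $Q_i$ splits, after passing to a linear section. We may assume that its rank is at least two. Let $Y\supseteq Y_i$ be defined by those equations of $Y_i$ whose degree is at most $2C_0w_i$. After cutting by $c$ general hyperplanes, $Y$ and $Y_i$ are smooth. The bundle $N^*_{X/Y}$ has a filtration whose quotients are the $Q_k^*$ with $k\geq i$, and line bundles $\O_X(-e)$ with $e>2C_0w_i$. Hence, for $j\geq1$, the bundle $Q_i\otimes Q_i^*\otimes S^jN^*_{X/Y}$ is filtered by bundles
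\[
Q_i\otimes Q_i^*\otimes\bigotimes_{k\geq i}S^{j_k}Q_k^*\otimes\O_X(-t),\qquad t\geq0,
\]
where either $t>2C_0w_i$ or some $j_k$ is positive. In both cases, by \eqref{tight} and since $s_k\geq s_i$,
\[
-t<-2C_0w_i+\sum_{k\geq i}j_k(s_k-C_0w_k).
\]
Proposition~\ref{sym} shows that the second cohomology groups of these bundles vanish. By Proposition~\ref{extension}, after cutting by $c$ more hyperplanes, $Q_i$ extends to $Y$. By \eqref{small}, the degrees of $Y$ add up to at most $2cC_0\eps_2n$. Since $\eps_2$ is small, Theorem~\ref{split} applies and $Q_i$ splits.

Thus, whatever the rank of $Q_i$, we may assume that $Y_i$ is smooth and that $Q_i=\bigoplus_a\O_X(e_a)$. By \eqref{tight}, $e_a\leq5s_i/4$. The surjection $N_{X/Y_i}\to Q_i$ is given by sections of the bundles $N^*_{X/Y_i}(e_a)$. The obstructions to lifting them to formal sections of $\O_{Y_i}(e_a)$ vanishing on $X$ lie in the groups
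\[
H^1\big(X,(S^jN^*_{X/Y_i})(e_a)\big),\qquad j\geq2.
\]
These vanish by Proposition~\ref{sym}, since $\sum_{k\geq i}j_k(s_k-C_0w_k)\geq3s_i/2$ when $\sum j_k\geq2$. By Lemma~\ref{algebraic}~(2), the formal sections extend to $Y_i$. They then lift to forms on $\p^N$, because $Y_i$ is a complete intersection. Adding these forms to the equations of $Y_i$, we obtain $Y_{i+1}$.

Finally, $Y_{l+1}$ is integral of dimension $n$, so it equals $X$.
\end{proof}

\begin{Theorem}\label{main}
For each $c$ there are positive constants $n_0,\eps$ such that a manifold $X\subset\p^{n+c}$ of dimension $n\geq n_0$ is a complete intersection in each of the following cases:
\begin{enumerate}
\item $K_X=kH$ with $k\leq\eps n^2/\log n$;
\item $X$ is scheme theoretically defined by equations of degree at most $\eps n^2/\log n$;
\item $c(\N)=\prod_{i=1}^c(1+d_iH)$, where the $d_i$ are positive, $d_i\geq2d_{i+1}$ for all $i<c$, and $d_1\leq e^{\eps n}$.
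\end{enumerate}
\end{Theorem}

\begin{proof}
The bundle $\N$ has size $c_1(\N)$, so its roots have modulus at most $Cc_1(\N)$. In case (1), $c_1(\N)=k+N+1$. In case (2), if the equations have degree at most $d$, then $\N^*(d)$ is globally generated and $c_1(\N)\leq cd$. In both cases, for $\eps$ small and $n$ large, no root satisfies the first inequality of Theorem~\ref{roots}. In case (3), no two roots satisfy both inequalities.
\end{proof}

\begin{Remarks}
\begin{enumerate}
\item In Theorem~\ref{main}~(2) it is enough that the equations define $X$ near one of its points, since this already gives $c_1(\N)\leq cd$.

\item The same proof shows that, for $n$ large, a nef bundle of rank $r$ on $\p^n$ with $c_1\leq\eps(r)n^2/\log n$ splits. Take $X=Y=\p^n\subset\p^{n+r}$, filter the bundle by repeated use of Proposition~\ref{gap}, and apply Theorem~\ref{split} to the graded pieces.

\item The (HC) itself remains open. Our constants are effective, but $n_0$ and $1/\eps$ grow at least exponentially with $c$. Unlike \cite{IR}, we therefore obtain nothing near the boundary $n=2c+1$.

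\item The logarithm is lost only in Proposition~\ref{gap}. The exponent two is the limit of the method: a bundle of size $D$ is controlled up to errors of order $D/n$, while Lemma~\ref{integer} and the count of multisecant lines in Theorem~\ref{split} both tolerate errors of order $n$ at most.
\end{enumerate}
\end{Remarks}

\end{document}
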